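\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in, bottom=1in, left=1.25in, right=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ZT}{\mathbb{Z}_2}
\newcommand{\ZH}{\mathbb{Z}_3}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\MI}{\mathcal{I}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\MP}{\mathcal{P}}
\newcommand{\MH}{\mathcal{H}}
\newcommand{\tM}{\tilde{M}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\epsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\bz}{\bar z}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\divv}{div}
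\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Nondegenerate $\ZT$ harmonic 1-forms in every conformal class]{Existence of nondegenerate $\ZT$ harmonic 1-forms in every conformal class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient topological condition for a cohomology class, with a given branch set, to be represented by a nondegenerate $\ZT$ harmonic 1-form for some metric on a closed manifold of dimension at least three. The metric can be found in any conformal class. More generally, a conformal change near the branch set prescribes any finite number of asymptotic coefficients of all multivalued harmonic 1-forms at once, up to one positive constant. In particular, a link in $S^3$ is the branch set of a nondegenerate $\ZT$ harmonic 1-form for some metric if and only if its determinant is zero.
\end{abstract}
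\maketitle

\section{Introduction}
\subsection{The multivalued harmonic 1-forms}
Throughout, $M$ is a closed connected oriented $n$-manifold and $L\subset M$ is a nonempty closed cooriented submanifold of codimension 2. We fix a flat real line bundle $\MI$ on $M\setminus L$, with structure group $\{\pm1\}$, whose monodromy around every meridian of $L$ is $-1$. Given a smooth metric $g$, a multivalued harmonic 1-form is an $\MI$ valued 1-form $v\in L^2$ with
$$dv=d\star_gv=0\quad\text{on }M\setminus L.$$
It is a $\ZT$ harmonic 1-form if it is nonzero and bounded. Such forms arose in Taubes' work \cite{Taubes} on diverging sequences of $PSL(2,\CC)$ connections.

The bundle $\MI$ determines a double cover $\tM$ of $M$ branched along $L$. Let $H^1_-$ be the $-1$ eigenspace of the covering involution on $H^1(\tM;\RR)$. By Hodge theory, the multivalued harmonic 1-forms correspond bijectively to the classes $\chi\in H^1_-$, and we denote them by $v^g_\chi$. Boundedness imposes infinitely many conditions on this finite dimensional space. The goal of this paper is to show that for $n\geq3$ these conditions can always be met by a conformal change of the metric.

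\subsection{The expansions of the multivalued harmonic 1-forms}
The normal bundle $N$ of $L$ is a Hermitian line bundle, and the normal bundle of $L$ in $\tM$ is a square root $N^{\frac12}$. We use Fermi coordinates $(t,z)$, where $t$ is a coordinate on $L$ and $z=re^{\ii\theta}$ is a unitary coordinate on the fibers of $N$. By a half-integer we mean an element of $\frac12+\mathbb Z$. Near $L$, a multivalued harmonic 1-form is $v=du$ for a unique section $u$ of $\MI$, and
\begin{equation}\label{eq_expansion}
u\sim\Re\sum_{\nu=\frac12,\frac32,\dots}z^\nu\big(A_\nu(t)+\bz\,(\cdots)\big),\qquad A_\nu\in\Gamma(N^{-\nu}),
\end{equation}
where the dots are power series in $z,\bz$ determined by $A_\nu$. See \cite{Donaldson,Mazzeo}, and Lemma \ref{lem_expansion} below. The form $v$ is bounded exactly when $A:=A_{1/2}$ vanishes identically. Its leading term is then $d\Re(Bz^{\frac32})$, where $B:=A_{3/2}$.

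\begin{definition}
A $\ZT$ harmonic 1-form is nondegenerate if $B$ has no zeros on $L$.
\end{definition}

He \cite{He} found a sufficient topological condition for existence. Suppose $L$ is the fixed set of a $\ZH$ action which lifts to $\tM$, commutes with the involution and preserves $\chi$. Then $v^g_\chi$ is bounded for invariant metrics $g$, and when $n=3$ and $\chi\ne0$ it is nondegenerate for generic ones.

Several later constructions do without symmetry. Gluing and surgery methods are developed in \cite{HeParker,Yan,CHY}. For $n=3$, Salm \cite{Salm} treats links with $\dim H^1_->2b_0(L)$, the class being prescribed modulo a subspace of dimension $2b_0(L)$. Chen, He and Salm \cite{CHS} realize every compact codimension 2 submanifold of $\RR^n$ with trivial normal bundle as a branch set, and insert such models into closed manifolds that already carry a harmonic form. Chen and He \cite[Theorem 1.5]{ChenHe} construct, on every closed oriented 3-manifold and for some metric, a nondegenerate form branched along two knots lying in disjoint balls. In particular, such forms exist on $S^3$. He and Salm \cite{HeSalm} note that nondegeneracy forces $N^{-\frac32}$ to be trivial. Under this hypothesis they perturb a $\ZT$ harmonic 1-form with nowhere vanishing leading coefficient of higher order to a nondegenerate one.

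\subsection{Main results}
Our main theorem says that the first coefficients in \eqref{eq_expansion} obey no constraint other than linearity in $\chi$.

\begin{theorem}\label{thm_main}
Let $n\geq3$, let $g_0$ be a smooth metric on $M$, let $U$ be a neighborhood of $L$, and let $K$ be a positive half-integer. For $\nu=\frac12,\dots,K$, let $b_\nu:H^1_-\to\Gamma(N^{-\nu})$ be any real linear map into smooth sections. Then there are a smooth metric $g$ conformal to $g_0$ and a constant $c>0$ such that the following holds:
\begin{itemize}
\item[(i)] $g=g_0$ outside $U$, and $g-g_0$ vanishes to infinite order along $L$.
\item[(ii)] $A_\nu(v^g_\chi)=c\,b_\nu(\chi)$ for all $\chi\in H^1_-$ and all $\nu\leq K$.
\end{itemize}
\end{theorem}

This removes the symmetry hypothesis from the existence statement of \cite{He}, in every dimension $n\geq 3$, and replaces it by a condition which is also necessary.

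\begin{theorem}\label{thm_criterion}
Let $n\geq3$.
\begin{itemize}
\item[(i)] Every conformal class on $M$ contains a metric $g$ for which $v^g_\chi$ is bounded for all $\chi\in H^1_-$.
\item[(ii)] Let $\chi\neq0$. There is a metric $g$ for which $v^g_\chi$ is a nondegenerate $\ZT$ harmonic 1-form if and only if
\begin{equation}\label{eq_chern}
3c_1(N^{\frac12})=0\in H^2(L;\mathbb Z).
\end{equation}
In that case every conformal class contains such a metric.
\item[(iii)] Assume \eqref{eq_chern}, and let $V\subset H^1_-$ be a subspace of codimension at most 2. The metric in (i) can be chosen so that $v^g_\chi$ is nondegenerate exactly when $\chi\notin V$.
\end{itemize}
\end{theorem}

It is asked in \cite{CHS} to what extent the topology of $M$ constrains the branch set. By (i), once the metric may vary, the only constraint on $(L,\MI)$ is the Hodge theoretic one, $H^1_-\neq0$. On 3-manifolds \eqref{eq_chern} is automatic, and we obtain the converse of an obstruction due to Haydys \cite{Haydys}.

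\begin{corollary}\label{cor_links}
If $n=3$, every nonzero $\chi\in H^1_-$ is represented by a nondegenerate $\ZT$ harmonic 1-form for some metric in any given conformal class. A link $L\subset S^3$ is the branch set of a nondegenerate $\ZT$ harmonic 1-form for some metric if and only if $\det(L)=0$. The metric can then be taken conformal to the round one.
\end{corollary}

\begin{corollary}\label{cor_all}
Every closed connected oriented Riemannian manifold of dimension $n\geq3$ admits a nondegenerate $\ZT$ harmonic 1-form after a conformal change supported in an arbitrarily small ball.
\end{corollary}

These statements are sharp in the following respects. Some change of metric is needed, since the Weitzenb\"ock formula excludes $\ZT$ harmonic 1-forms when the Ricci curvature is positive. The theorems fail for $n=2$: on $S^2$ with four branch points $H^1_-\neq0$, but there is no nonzero holomorphic quadratic differential. Finally, the codimension in (iii) cannot be increased, because for each $t\in L$ the map $\chi\mapsto B(v_\chi^g)(t)$ has real rank at most 2. The conformal factors we construct are not close to 1, and we make no claim about the zeros of $v^g_\chi$ away from $L$.

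The proof of Theorem \ref{thm_main} has two parts. We regard the conformal factor as an electrical conductivity. First we insulate a tube around $L$ and feed it through finitely many thin wires. Winding a wire once more around $L$ reverses its current, and this lets us approximate arbitrary harmonic sections in the tube. The use of thin fibers to produce nonlocal couplings comes from homogenization theory; see in particular Camar-Eddine and Seppecher \cite{CS}. Second, we remove the error by a Newton iteration whose corrections are supported in shells shrinking to $L$. Nash--Moser methods were introduced into this subject by Donaldson \cite{Donaldson}, who moves $L$. Here $L$ stays fixed, and one scalar function corrects all cohomology classes simultaneously.

\section{Expansions and the Green formula}
In this section we collect the linear analysis, keeping track of how the estimates depend on the radius of the tube. Gradients, norms and $\Delta=\divv\na$ refer to $g_0$. We write $T_\rho=\{r<\rho\}$, and $\rho$ is always small.

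\subsection{Conformal changes}
A \emph{conductivity} is a measurable function $a$ on $M$ bounded between two positive constants. If $a$ is smooth, the metric $g=a^{2/(n-2)}g_0$ has $\star_g=a\star_{g_0}$ on 1-forms.

Let $\MH$ be the space of locally $H^1$ sections $u$ of $\MI$ on $M\setminus L$ with $du\in L^2$, and define $\MH(T_\rho)$ in the same way. Sections of $\MI$ are antiperiodic in $\theta$, so $\int u^2d\theta\leq4\int(\pa_\theta u)^2d\theta$ on each meridian. This gives the Hardy inequality
\begin{equation}\label{eq_hardy}
\|u/r\|_{L^2(T_\rho)}\leq C\|du\|_{L^2(T_\rho)},
\end{equation}
with $C$ independent of $\rho$. Hence sections vanishing near $L$ are dense. As $\MI$ has no nonzero parallel section, $\|du\|_{L^2}$ is a Hilbert norm on these spaces which controls $\|u\|_{L^2}$.

The involution acts trivially on the cohomology of a tube around $L$ in $\tM$. So we may represent $\chi\in H^1_-$ by a closed $\MI$ valued 1-form $\omega_\chi$, linear in $\chi$, which vanishes on a fixed tube. We always assume that this tube contains $T_{4\rho}$. Let $u^a_\chi\in\MH$ be the minimizer of $\int_Ma|\omega_\chi+du|^2$, so that
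\begin{equation}\label{eq_weak}
\int_Ma\lan\omega_\chi+du^a_\chi,d\zeta\ran=0\quad\text{for all }\zeta\in\MH.
\end{equation}
For smooth $a$ we have $v^g_\chi=\omega_\chi+du^a_\chi$. If conductivities $a_j$ with uniform upper and lower bounds converge to $a$ almost everywhere, then $u^{a_j}_\chi\to u^a_\chi$ in $\MH$. Indeed, \eqref{eq_weak} bounds the difference by $C\|(a_j-a)(\omega_\chi+du^a_\chi)\|_{L^2}$.

\subsection{Formal solutions}
In a Fermi chart, let $\MP$ be the ring of formal power series in $z,\bz$ whose coefficients are smooth functions of $t$. We let $\Delta$ act on formal series through the Taylor expansion of $g_0$. The degree of $z^s\bz^{s'}$ is $s+s'$. Formal solutions with prescribed leading term also appear in \cite{HeSalm}. We will need the additional identity \eqref{eq_amplitude}, which comes from a transport equation as in Hadamard's parametrix.

\begin{lemma}\label{lem_formal}
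Let $s$ be a half-integer of either sign and let $\eta\in\Gamma(N^{-s})$. There is a unique $\Phi_s(\eta)\in z^s(\eta+\bz\MP)$ with $\Delta\Phi_s(\eta)=0$. Its coefficients are linear differential operators applied to $\eta$. Moreover, there is a series $e_s(t,\bz)=1+\MO(\bz)$, independent of $\eta$, such that
\begin{equation}\label{eq_amplitude}
\Phi_s(\eta)\equiv\eta\,e_sz^s\mod z^{s+1}\MP.
\end{equation}
\end{lemma}
\begin{proof}
By the Gauss lemma $\na(z\bz)=2(z\pa_z+\bz\pa_{\bz})$, that is, $\bz(\na z-2\pa_{\bz})=-z(\na\bz-2\pa_z)$. Therefore
\begin{equation}\label{eq_gauss}
\na z\equiv2\pa_{\bz}\mod z,
\end{equation}
and in particular $\lan dz,dz\ran\in z\MP$, where the inner product is extended complex bilinearly. For $Y\in\MP$, the product rule now gives
\begin{equation}\label{eq_transport}
\Delta(z^sY)\equiv4s\,z^{s-1}(\pa_{\bz}Y+f_sY)\mod z^s\MP,
\end{equation}
where $4f_s=\Delta z+(s-1)\lan dz,dz\ran/z\in\MP$. Thus $\Delta$ maps $z^s\MP$ to $z^{s-1}\MP$. On a monomial, $\Delta$ agrees with $4\pa_z\pa_{\bz}$ up to terms of higher degree. For integers $j,j'\geq0$,
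$$4\pa_z\pa_{\bz}\big(z^{s+j}\bz^{j'+1}\big)=4(s+j)(j'+1)z^{s+j-1}\bz^{j'},$$
and the constant is nonzero. So $\Delta(\eta z^s)$ can be cancelled degree by degree, in exactly one way, by an element of $z^s\bz\MP$. Finally, if $\Phi_s(\eta)=z^sY$, then \eqref{eq_transport} says that $Y|_{z=0}$ solves the linear ordinary differential equation $\pa_{\bz}Y+f_sY=0$ with initial value $\eta$. This proves \eqref{eq_amplitude}.
\end{proof}

By uniqueness, $\Phi_s(\eta)$ does not depend on the chart. For an integer $J$, we write $\Phi^J_s(\eta)$ for the sum of its terms of degree less than $J$. Then $\Re\Phi^J_s(\eta)$ is a section of $\MI$ near $L$.

\subsection{Estimates on small tubes}
We use norms adapted to the scale $\rho$. For a section $\eta$ on $L$ and a section $f$ on a tube, put
$$\|\eta\|_k=\sum_{j\leq k}\rho^j\sup|\na^j\eta|,\qquad[f]_{k,J}=\sum_{j\leq k}\sup\,(r/\rho)^{-J}|X_1\cdots X_jf|.$$
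Here the $X$'s run over $\rho\pa_t$, $r\pa_r$, $\pa_\theta$ in a fixed finite atlas. From now on, $f=\MO(r^J)$ means that $[f]_{k,J}$ is finite for every $k$. For example, $\Delta\Phi_s^J(\eta)=\MO(r^{J-2})$.

The next lemma is a scaled form of the expansion in \cite{Donaldson,Mazzeo}.

\begin{lemma}\label{lem_expansion}
Let $J\geq1$ be an integer, and let $w\in\MH(T_\rho)$ satisfy $\Delta w=f=\MO(r^{J-2})$. There are unique smooth sections $A_\nu(w)\in\Gamma(N^{-\nu})$, $0<\nu<J$, such that
$$R:=w-\sum_{0<\nu<J}\Re\Phi^J_\nu(A_\nu(w))=\MO(r^J)\quad\text{on }T_{\rho/2}.$$
For each $k$ there are $k'$ and $C$, independent of $\rho$, such that
$$\sum_{\nu}\rho^\nu\|A_\nu(w)\|_k+[R]_{k,J}\leq C\big(\rho^{1-\frac n2}\|dw\|_{L^2(T_\rho)}+\rho^2[f]_{k',J-2}\big).$$
For fixed $\rho$, the same holds for $\divv(a\na w)=f$ if $a$ is a smooth conductivity and $a-1$ vanishes to infinite order along $L$. The constants are uniform when $a$ and $1/a$ are bounded in $C^\infty(T_\rho)$.
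\end{lemma}
\begin{proof}
On unit balls centered on $L$, the metrics $\rho^{-2}g_0$ are uniformly elliptic and bounded in $C^\infty$ in their Fermi coordinates. The formal solutions are compatible with rescaling. So it suffices to prove a local estimate with $\rho=1$, and we may shrink the ball finitely many times.

The fields $\pa_t$, $r\pa_r$, $\pa_\theta$ are smooth and tangent to $L$, so their local flows preserve $(L,\MI)$. Take difference quotients along these flows in the weak equation and apply the Caccioppoli inequality. The source is handled by \eqref{eq_hardy}, since $rf=\MO(1)$. By induction, every $X_1\cdots X_jw$ has finite energy on a smaller ball. By \eqref{eq_hardy} again, these derivatives lie in $L^2(\frac{dr}{r}d\theta\,dt)$. The Sobolev inequality in the variables $(\log r,\theta,t)$ gives $w=\MO(1)$, with the required bounds. This step applies equally to $\divv(a\na\,\cdot\,)$. In that case $\Delta w=f/a-\lan d\log a,dw\ran$ and the last term vanishes to infinite order, so the last assertion of the lemma reduces to the case $a=1$.

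We have $r^2\Delta=(r\pa_r)^2+\pa_\theta^2+rP$, where $P$ is a second order operator in the $X$'s with coefficients smooth in $(t,r,\theta)$. Suppose that for some integer $0\leq j<J$ we have found $A_\nu$, $\nu<j$, with
$$R_j:=w-\sum_{\nu<j}\Re\Phi_\nu^J(A_\nu)=\MO(r^j).$$
As $\Delta R_j=\MO(r^{J-2})$, the coefficient $y$ of $e^{\ii\nu\theta}$ in $R_j$ satisfies
$$\big((r\pa_r)^2-\nu^2\big)y=\MO(r^{j+1}).$$
Here $\nu$ is a half-integer, so $|\nu|$ is at distance at least $\frac12$ from $j+1$. Variation of constants gives a particular solution which is $\MO(r^{j+1})$, uniformly in $\nu$. The difference from $y$ is a combination of $r^{\pm\nu}$ and is $\MO(r^j)$. It is therefore zero if $|\nu|<j$, and otherwise a multiple of $r^{|\nu|}$, with coefficient controlled at the outer radius. This multiple is $\MO(r^{j+1})$ unless $|\nu|=j+\frac12$. The same applies to all derivatives, and the bounds on the $\theta$ derivatives make the sum over $\nu$ converge. Thus $R_j=\Re(A_{j+1/2}z^{j+1/2})+\MO(r^{j+1})$ with $A_{j+1/2}$ smooth, which completes the induction. Uniqueness follows by looking at the term of lowest degree.
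\end{proof}

\subsection{The Green formula}
We detect the coefficients $A_\mu$ by pairing with singular solutions.

\begin{lemma}\label{lem_green}
For each positive half-integer $\mu$ there is an expression
\begin{equation}\label{eq_hat}
\hat A_\mu=-2\pi\mu A_\mu+\sum_{0<\nu<\mu}D_{\mu\nu}A_\nu,
\end{equation}
where the $D_{\mu\nu}$ are real linear differential operators depending only on $g_0$, with the following property. Let $a$ be a smooth conductivity equal to $1$ on $T_\rho$, and let $\eta\in\Gamma(N^\mu)$. Then there is a smooth section $G=G_{\mu,\eta}$ of $\MI$ with $\divv(a\na G)=0$ on $M\setminus L$ such that:
\begin{itemize}
\item[(i)] For each integer $J\geq1$, on $T_{\rho/2}$,
$$G=\Re\Phi^J_{-\mu}(\eta)+\sum_{0<\nu<J}\Re\Phi^J_\nu(\eta_\nu)+R,$$
where $\sum_\nu\rho^\nu\|\eta_\nu\|_k+[R]_{k,J}\leq C\rho^{-\mu-n}\|\eta\|_{k'}$. Here $C$ and $k'$ are independent of $\rho$ and $a$.
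\item[(ii)] If $F$ is a smooth $\MI$ valued 1-form with compact support in $M\setminus L$, and $w\in\MH$ solves $\divv(a\na w)=-\divv F$, then
$$\int_M\lan F,dG\ran=\Re\int_L\eta\,\hat A_\mu(w).$$
\end{itemize}
\end{lemma}
\begin{proof}
Let $\beta$ be a cutoff function of $r/\rho$, equal to 1 on $T_{\rho/2}$ and supported in $T_\rho$. Put $f=-\Delta(\beta\Re\Phi^J_{-\mu}(\eta))$. By scaling, $\rho^2[f]_{k,J-2}\leq C\rho^{-\mu}\|\eta\|_{k'}$. Let $G'\in\MH$ solve $\divv(a\na G')=f$. As $f$ is supported in $T_\rho$, where $a=1$, \eqref{eq_hardy} gives $\|dG'\|_{L^2(T_\rho)}\leq C\|rf\|_{L^2}$ with $C$ independent of $a$. Set $G=\beta\Re\Phi^J_{-\mu}(\eta)+G'$. Two choices of $J$ give solutions whose difference lies in $\MH$, so $G$ does not depend on $J$. Lemma \ref{lem_expansion} applied to $G'$ proves (i).

For all small $\ep$, integration by parts on $M\setminus T_\ep$ gives
$$\int_M\lan F,dG\ran=\int_{r=\ep}(w\,\pa_rG-G\,\pa_rw).$$
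So the left side is the coefficient of $\ep^0$ in the expansion of the right side. The terms $\Phi_\nu(\eta_\nu)$ of $G$ contribute $\MO(\ep)$. The pair $\Phi_\nu(A_\nu(w))$, $\Phi_{-\mu}(\eta)$ contributes powers $\ep^{\nu-\mu+j}$ with $j\geq0$. For $\nu=\mu$ the constant term is $-2\pi\mu\Re\int_L\eta A_\mu(w)$. For $\nu<\mu$ it is the integral of a bilinear differential expression in $\eta$ and $A_\nu(w)$, and integration by parts on $L$ defines $D_{\mu\nu}$.
\end{proof}

\section{Existence}
We now prove Theorem \ref{thm_main}. We may assume $m:=\dim H^1_->0$. Fix a basis $\chi_1,\dots,\chi_m$ and write $\omega_i=\omega_{\chi_i}$.

\subsection{Approximate solutions}
\begin{proposition}\label{prop_wires}
Let $h_1,\dots,h_m\in\MH(T_{2\rho})$ be harmonic and smooth up to $\{r=2\rho\}$, and let $\delta>0$. There are a constant $c>0$ and a smooth conductivity $a$, equal to $1$ outside the shell $S=\{2\rho\leq r\leq3\rho\}$, such that
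$$\|d(c^{-1}u^a_{\chi_i}-h_i)\|_{L^2(T_\rho)}<\delta,\qquad i=1,\dots,m.$$
\end{proposition}
\begin{proof}
In this proof $\rho$ is fixed. Write $T=T_{2\rho}$ and $\Omega=M\setminus T_{3\rho}$, and note that $\Omega$ is connected. Let $Z$ be the set of $\zeta\in\MH(T)$ which are smooth near $\pa T$ and have $\|\zeta\|_{C^1(\pa T)}\leq1$. For $w\in\MH(T)$,
\begin{equation}\label{eq_dual}
\|dw\|_{L^2(T_\rho)}\leq C\sup_{\zeta\in Z}\Big|\int_T\lan dw,d\zeta\ran\Big|.
\end{equation}
To see this, take $F$ of unit norm in $L^2(T_\rho)$ and let $\zeta\in\MH(T)$ represent the functional $w\mapsto\int_{T_\rho}\lan F,dw\ran$. Then $\zeta$ is harmonic for $r>\rho$ and has zero Neumann data, so elliptic regularity bounds it in $C^1(\pa T)$.

\emph{Step 1: the exterior solutions.} Let $u_i^\Omega$ minimize $\int_\Omega|\omega_i+du|^2$. It is smooth, and near $\pa\Omega$ it is harmonic with zero Neumann data. We claim that $u^\Omega_1,\dots,u^\Omega_m$ are linearly independent on each component $Y$ of $\pa\Omega$.

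Suppose that the combination $u^\Omega$ corresponding to a class $\chi$ vanishes on $Y$. Its extension by zero across $Y$ is harmonic. By unique continuation \cite{Aronszajn}, $\omega_\chi+du^\Omega$ vanishes near $Y$, and hence on all of $\Omega$. Then $u^\Omega$ is parallel near $\pa\Omega$, so the monodromy forces it to vanish there. Extending it by zero shows that $\omega_\chi$ is exact, and $\chi=0$. This proves the claim. In other words, the vectors $(u^\Omega_1(y),\dots,u^\Omega_m(y))$, $y\in Y$, which are defined up to sign, span $\RR^m$.

\emph{Step 2: the arcs.} Let $\delta'>0$. We have $\int_T\lan dh_i,d\zeta\ran=\int_{\pa T}\zeta\,\pa_rh_i$. Uniformly for $\zeta\in Z$, this vector of $m$ integrals is approximated by a Riemann sum $\sum_x\zeta(x)V_x$ with $V_x\in\MI_x\otimes\RR^m$. By Step 1, each $V_x$ is a linear combination of vectors $(u_i^\Omega(y))_i$, parallel transported to $x$ along paths in $S$. Adding a meridian to a path changes the sign of the transport, so we may take all the coefficients positive. We obtain finitely many numbers $\lambda_j>0$ and paths $\gamma_j$ in $S$, from $x_j\in\pa T$ to $y_j\in\pa\Omega$, such that
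\begin{equation}\label{eq_riemann}
\Big|\int_T\lan dh_i,d\zeta\ran-\sum_j\lambda_ju_i^\Omega(y_j)\zeta(x_j)\Big|<\delta'\qquad(\zeta\in Z,\ 1\leq i\leq m).
\end{equation}
Here $\MI$ is trivialized along each $\gamma_j$. Since $n\geq3$, after a small perturbation the $\gamma_j$ are disjoint embedded arcs which meet $\pa S$ orthogonally and only at their endpoints. We may keep \eqref{eq_riemann} valid in doing so.

\emph{Step 3: the wires.} Let $\ell_j$ be the length of $\gamma_j$, and let $\mathbb D_s\subset\RR^{n-1}$ be the disk of radius $s$. Choose coordinates $(x',\tau)\in\mathbb D_{s_0}\times[0,\ell_j]$ on disjoint neighborhoods of the arcs in $S$. We require that the two end disks lie in $\pa S$ and that the metric be Euclidean at the points of $\gamma_j=\{x'=0\}$. For $2s<s_0$, let $W_j=\mathbb D_s\times[0,\ell_j]$, and define a conductivity on $S$ by
$$\alpha=\lambda_j\ell_j/|\mathbb D_s|\ \text{ on }W_j,\qquad\alpha=s\ \text{ elsewhere}.$$
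For a section $f$ on $\pa S$, let $Q(f)$ be the minimum of $\int_S\alpha|du|^2$ over the extensions $u$ of $f$. We claim that, uniformly for $\|f\|_{C^1}\leq1$,
\begin{equation}\label{eq_network}
\Big|Q(f)-\sum_j\lambda_j\big(f(y_j)-f(x_j)\big)^2\Big|\leq Cs.
\end{equation}
The lower bound for $Q(f)$ follows from the Cauchy--Schwarz inequality on the segments $x'=\text{const}$ in $W_j$.

For the upper bound, let $\tilde f$ be an extension of $f$ with bounded $C^1$ norm. Let $l_j(\tau)$ be the affine function going from $f(x_j)$ to $f(y_j)$. Near $\gamma_j$, replace $\tilde f$ by
$$u=(1-\beta)\tilde f+\beta l_j,\qquad\beta=\beta_0(|x'|/s)\min\{1,\tau/s,(\ell_j-\tau)/s\},$$
where $\beta_0$ is a cutoff function equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The part of $W_j$ with $s\leq\tau\leq\ell_j-s$ contributes $\lambda_j(f(y_j)-f(x_j))^2$ to the energy, up to an error $Cs$. On the two ends of $W_j$ we have $|\tilde f-l_j|\leq Cs$, so $|du|\leq C$ and the contribution is at most $Cs$. The complement of the wires contributes at most $Cs(1+s^{-2}s^{n-1})\leq Cs$. This proves \eqref{eq_network}.

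Let $f_i$ be $0$ on $\pa T$ and $u^\Omega_i$ on $\pa\Omega$. Let $f_\zeta$ be $\zeta$ on $\pa T$ and $0$ on $\pa\Omega$. Polarizing \eqref{eq_network} and using \eqref{eq_riemann}, we can fix $s$ so small that
\begin{equation}\label{eq_polar}
\Big|\int_T\lan dh_i,d\zeta\ran+Q(f_i,f_\zeta)\Big|<2\delta'\qquad(\zeta\in Z).
\end{equation}

\emph{Step 4: insulation.} Let $a_c$ equal $c\alpha$ on $S$ and $1$ elsewhere, and write $u_i^c=u_{\chi_i}^{a_c}$. Compare $u_i^c$ with a fixed section equal to $0$ on $T$ and to $u_i^\Omega$ on $\Omega$. Since $\omega_i+du_i^\Omega$ is orthogonal to exact forms on $\Omega$, minimality gives
$$\|du^c_i\|^2_{L^2(T)}+\|d(u^c_i-u_i^\Omega)\|^2_{L^2(\Omega)}\leq Cc.$$
By the Poincar\'e and trace inequalities, $u_i^c|_{\pa S}\to f_i$ in $H^{1/2}(\pa S)$ as $c\to0$.

Extend $\zeta\in Z$ to $S$ by the minimizer for $Q(f_\zeta)$, and to $\Omega$ by zero. Testing \eqref{eq_weak} with this extension gives
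$$c^{-1}\int_T\lan du_i^c,d\zeta\ran=-Q(u^c_i|_{\pa S},f_\zeta)\longrightarrow-Q(f_i,f_\zeta),$$
uniformly for $\zeta\in Z$. By \eqref{eq_dual} and \eqref{eq_polar}, the required inequality holds for $a_c$ if $\delta'$, and then $c$, are small enough. Finally, approximate $a_c$ almost everywhere by smooth conductivities which equal $1$ outside $S$ and have uniform upper and lower bounds. The solutions converge in $\MH$, so the inequality persists.
\end{proof}

\subsection{Perturbation to exact solutions}
Put $b_{i\nu}=b_\nu(\chi_i)$ for $\nu\leq K$, and let $K'=K+m+n$. We choose auxiliary sections $b_{i\nu}\in\Gamma(N^{-\nu})$, $K<\nu\leq K'$, so that at every $t\in L$ the $m$ vectors
\begin{equation}\label{eq_independent}
(b_{i\nu}(t))_{0<\nu\leq K'}\in\bigoplus_{0<\nu\leq K'}N_t^{-\nu},\qquad i=1,\dots,m,
\end{equation}
are linearly independent over $\CC$. A generic choice works, because the complex $(m+n)\times m$ matrices of rank less than $m$ have real codimension $2n+2>\dim L$. Fix $\gamma>0$ such that independence persists whenever each $b_{i\nu}(t)$ is changed by at most $\gamma$. Define $\hat b_{i\mu}$ from the $b_{i\nu}$ by \eqref{eq_hat}.

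Given a constant $c>0$ and a smooth conductivity $a$, write $u_i=c^{-1}u^a_{\chi_i}$. We say that $a$ is \emph{$(\rho,q)$-accurate} if $a=1$ on $T_\rho$ and, for all $i$,
\begin{itemize}
\item[(a)] $\|du_i\|_{L^2(T_\rho)}\leq1$,
\item[(b)] $\sup_L|A_\nu(u_i)-b_{i\nu}|\leq\gamma$ for $\nu\leq K'$,
\item[(c)] $\|\hat A_\mu(u_i)-\hat b_{i\mu}\|_{L^2(L)}\leq\rho^q$ for $\mu\leq K$.
\end{itemize}
The next proposition is one step of the iteration. Its constants do not depend on the conductivity outside $T_\rho$, which is essential since Proposition \ref{prop_wires} gives no bound on it.

\begin{proposition}\label{prop_step}
There is an integer $q_0$ such that for each integer $q\geq q_0$ there is $\rho(q)>0$, independent of $a$ and $c$, with the following property. Let $a$ be $(\rho,q)$-accurate with $\rho\leq\rho(q)$, and put $\rho'=\rho^{3/2}$. Then there is a smooth function $\phi$ supported in $\{\rho'<r<2\rho'\}\subset T_{\rho/2}$ such that the solutions $u_i'=c^{-1}u^{a+\phi}_{\chi_i}$ satisfy:
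\begin{itemize}
\item[(i)] $\|\phi\|_{C^k}\leq\rho$ for $k\leq q/2$.
\item[(ii)] $\|d(u_i'-u_i)\|_{L^2(T_\rho)}\leq\rho$, and $\sup_L|A_\nu(u_i')-A_\nu(u_i)|\leq\rho$ for $\nu\leq K'$.
\item[(iii)] $\|\hat A_\mu(u'_i)-\hat b_{i\mu}\|_{L^2(L)}\leq(\rho')^{q+1}$ for $\mu\leq K$.
\end{itemize}
\end{proposition}
\begin{proof}
We use $p$ for an exponent which may increase from line to line, but depends only on $n$, $m$ and $K$. In particular it is independent of $q$ and of the number $k$ of derivatives. The constants $C$ may depend on $q$ and $k$, but not on $\rho$, $a$ or $c$. We take $q_0$ large compared with $p$ and $K'$, and set $J=8q$.

\emph{Step 1: the error.} Let $\psi_{i\mu}=\hat b_{i\mu}-\hat A_\mu(u_i)$ for $\mu\leq K$. By (a) and Lemma \ref{lem_expansion},
\begin{equation}\label{eq_coefficients}
\|A_\nu(u_i)\|_k\leq C\rho^{1-\frac n2-\nu}\quad\text{for every }k\text{ and }\nu.
\end{equation}
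Hence $\|\psi_{i\mu}\|_k\leq C\rho^{-p}$ for every $k$. Sobolev embedding and interpolation on balls of radius $\rho$ in $L$ give
$$\|\psi\|_k\leq C\big(\rho^{1-\frac n2}\|\psi\|_{L^2(L)}\big)^{9/10}\|\psi\|_{10(k+n)}^{1/10}.$$
So (c) implies
\begin{equation}\label{eq_psi}
\|\psi_{i\mu}\|_k\leq C\rho^{9q/10-p}\quad\text{for every }k.
\end{equation}

\emph{Step 2: the expansion of $\lan du_i,dG\ran$.} Let $\mu\leq K$, $\eta\in\Gamma(N^\mu)$ and $G=G_{\mu,\eta}$. Write the volume form near $L$ as $\vartheta\,r\,dr\,d\theta\,d\mathrm{vol}_L$, where $\vartheta$ is smooth and equals $1$ on $L$. Apply Lemmas \ref{lem_expansion} and \ref{lem_green}(i) to a sufficiently high order. On $T_{\rho/2}$, the function $\vartheta\lan du_i,dG\ran$ is then a finite sum of monomials $z^s\bz^{s'}$, with coefficients depending on $t$, plus a remainder bounded by
\begin{equation}\label{eq_remainder}
C\rho^{-p}(r/\rho)^J\|\eta\|_{k'}.
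\end{equation}
The degrees $l=s+s'$ are integers with $-K-2<l<J$. A monomial is determined by its degree and its angular frequency $s-s'$.

For positive half-integers $\lambda\leq K$ and $\nu\leq K'$, let $P^{i\mu}_{\lambda\nu}(\eta)$ be the coefficient of $z^{-\lambda-1}\bz^{\nu-1}$. To compute it, write formally $2u_i\sim W+\overline W$, where $W=\sum_\nu\Phi_\nu(A_\nu(u_i))\in z^{1/2}\MP$. Similarly,
$$2G\sim\Phi_{-\mu}(\eta)+\overline{\Phi_{-\mu}(\eta)}+W'+\overline{W'},\qquad W'\in z^{1/2}\MP.$$
Products of two unconjugated series, or of two conjugated series, have only integer exponents. Among the mixed products, all except
$$\tfrac14\vartheta\lan d\overline W,d\Phi_{-\mu}(\eta)\ran\in z^{-\mu-1}\bz^{-1/2}\MP$$
have exponents of $z$ at least $-\frac12$. So only this product contributes to $P^{i\mu}_{\lambda\nu}$. We draw three conclusions.

First, $P^{i\mu}_{\lambda\nu}$ is a linear differential operator in $\eta$ of order bounded in terms of $K'$. Its coefficients are fixed linear differential expressions in finitely many $\overline{A_{\nu'}(u_i)}$, again bounded in number and order in terms of $K'$. By \eqref{eq_coefficients}, they have norms $\|\cdot\|_k\leq C\rho^{-p}$ for every $k$.

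Second, $P^{i\mu}_{\lambda\nu}=0$ if $\lambda>\mu$.

Third, for $\lambda=\mu$ the operator has order zero. Indeed, $\overline W\equiv\sum_\nu\overline{A_\nu(u_i)}\bz^\nu$ modulo $z$. So \eqref{eq_amplitude} and \eqref{eq_gauss} give $P^{i\mu}_{\mu\nu}(\eta)=\Theta^i_{\mu\nu}\eta$, where
\begin{equation}\label{eq_Theta}
\sum_\nu\Theta^i_{\mu\nu}\bz^{\nu-1}=-\frac\mu2\,(\vartheta e_{-\mu})|_{z=0}\sum_\nu\nu\,\overline{A_\nu(u_i)}\,\bz^{\nu-1}.
\end{equation}
Thus $(\Theta^i_{\mu\nu})_{\nu\leq K'}$ is obtained from $(\overline{A_\nu(u_i)})_{\nu\leq K'}$ by an invertible triangular transformation which depends only on $g_0$ and $\mu$. By (b) and \eqref{eq_independent}, the matrix $\Theta_\mu=(\Theta^i_{\mu\nu})_{i,\nu}$ takes values in a fixed compact set of matrices of rank $m$.

\emph{Step 3: the choice of $\phi$.} We look for sections $\xi_{\lambda\nu}\in\Gamma(N^{-\lambda-\nu})$, $\lambda\leq K$, $\nu\leq K'$, such that for all $i$, $\mu\leq K$ and $\eta$,
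\begin{equation}\label{eq_system}
\int_L\sum_{\lambda,\nu}\xi_{\lambda\nu}P^{i\mu}_{\lambda\nu}(\eta)=\int_L\eta\,\psi_{i\mu}.
\end{equation}
After integration by parts, this becomes
$$\sum_\nu\Theta^i_{\mu\nu}\xi_{\mu\nu}=\psi_{i\mu}-\sum_{\lambda<\mu}\sum_\nu(P^{i\mu}_{\lambda\nu})^{\mathrm t}\xi_{\lambda\nu},\qquad i=1,\dots,m,$$
where $\mathrm t$ denotes the formal transpose. We solve successively for $\mu=\frac12,\dots,K$, using the right inverse $\Theta_\mu^*(\Theta_\mu\Theta_\mu^*)^{-1}$. This is a smooth function of $\Theta_\mu$, which stays in a fixed compact set. By the chain rule and the Gagliardo--Nirenberg inequalities, its norm $\|\cdot\|_k$ is at most $C(1+\|\Theta_\mu\|_k)\leq C\rho^{-p}$. Together with \eqref{eq_psi}, this gives $\|\xi_{\lambda\nu}\|_k\leq C\rho^{9q/10-p}$ for every $k$.

As distinct powers are linearly independent, we can choose real functions $\kappa_l\in C_c^\infty(1,2)$ with
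$$2\pi\int_1^2\kappa_l(x)x^{l'+1}dx=\delta_{ll'}\quad\text{for all integers }-K-2<l,l'<J.$$
Define
$$\phi=\Re\sum_{\lambda,\nu}\xi_{\lambda\nu}(t)\,e^{\ii(\lambda+\nu)\theta}\,(\rho')^{\lambda-\nu}\,\kappa_{\nu-\lambda-2}(r/\rho').$$
This is a globally defined smooth function with the stated support. For every $k$,
\begin{equation}\label{eq_phi}
[\phi]_{k,0}\leq C\rho^{9q/10-p},\qquad\|\phi\|_{C^k}\leq C\rho^{9q/10-3k/2-p}.
\end{equation}
The second bound gives (i) when $q_0$ is large and $\rho$ is small.

Integrating against the $(\lambda,\nu)$ summand over a normal disk picks out exactly the monomial $z^{-\lambda-1}\bz^{\nu-1}$ among those of degree less than $J$. On the support of $\phi$ we have $r/\rho\leq2\rho^{1/2}$. Since $\lan du_i,dG\ran$ is real, \eqref{eq_remainder} and \eqref{eq_system} give
\begin{equation}\label{eq_pairing}
\Big|\int_M\phi\lan du_i,dG_{\mu,\eta}\ran-\Re\int_L\eta\,\psi_{i\mu}\Big|\leq C\rho^{4q-p}\|\eta\|_{k'}.
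\end{equation}

\emph{Step 4: the linear term.} Let $w_i\in\MH$ solve $\divv(a\na w_i)=-\divv(\phi\na u_i)$. Testing with $w_i$ and using (a) gives $\|dw_i\|_{L^2(T_\rho)}\leq\sup|\phi|$. On $T_\rho$ we have $\Delta w_i=-\lan d\phi,du_i\ran$, which is supported where $\rho'<r<2\rho'$. Lemma \ref{lem_expansion} bounds $[u_i]_{k,0}$ by $C\rho^{-p}$ there. So \eqref{eq_phi} gives $[\Delta w_i]_{k,K'-3/2}\leq C\rho^{9q/10-p}$ for every $k$. Applying Lemma \ref{lem_expansion} to the fixed order $K'+\frac12$, we get
\begin{equation}\label{eq_linear}
\|A_\nu(w_i)\|_k\leq C\rho^{9q/10-p}\quad\text{for every }k\text{ and all }\nu\leq K'.
\end{equation}
Let $E=\hat A_\mu(w_i)-\psi_{i\mu}$. Since $p$ is independent of $k$, \eqref{eq_psi} and \eqref{eq_linear} show that $\|E\|_k\leq C$ for every $k$. By Lemma \ref{lem_green}(ii), the left side of \eqref{eq_pairing} is $|\Re\int_L\eta E|$. Taking $\eta=\overline E$, we obtain
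\begin{equation}\label{eq_linearerror}
\|\hat A_\mu(w_i)-\psi_{i\mu}\|_{L^2(L)}\leq C\rho^{2q-p}.
\end{equation}

\emph{Step 5: the quadratic term.} The section $w_i'=u_i'-u_i-w_i\in\MH$ solves
$$\divv((a+\phi)\na w_i')=-\divv(\phi\na w_i).$$
As $a+\phi\geq\frac12$ on $T_\rho$, testing with $w'_i$ gives
$$\|dw_i'\|_{L^2(T_\rho)}\leq2\sup|\phi|^2\leq C\rho^{9q/5-p}.$$
The section $w_i'$ is harmonic on $T_{\rho'}$. By Lemma \ref{lem_expansion} at the scale $\rho'$, the coefficients $A_\nu(w_i')$, $\nu\leq K'$, and $\hat A_\mu(w_i')$, $\mu\leq K$, are bounded by $C\rho^{9q/5-p}$. These bounds and those of Step 4 give (ii). Combined with \eqref{eq_linearerror}, they also give
$$\|\hat A_\mu(u_i')-\hat b_{i\mu}\|_{L^2(L)}\leq C\rho^{9q/5-p}.$$
This is at most $\rho^{3(q+1)/2}$ when $q_0$ is large and $\rho\leq\rho(q)$, which proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
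We first construct a $(\rho,q_0)$-accurate conductivity for every small $\rho$. Fix an integer $J$ which is large compared with $q_0$ and with the exponent $p$ above, and put
$$\tilde h_i=\sum_{\nu\leq K'}\Re\Phi^J_\nu(b_{i\nu}).$$
These sections do not depend on $\rho$, and $\Delta\tilde h_i=\MO(r^{J-2})$. Let $h_i\in\MH(T_{2\rho})$ be harmonic with the same boundary values as $\tilde h_i$. By \eqref{eq_hardy}, $\|d(h_i-\tilde h_i)\|_{L^2}\leq C\rho^J$. Proposition \ref{prop_wires} with $\delta=\rho^J$ gives $c$ and $a_0$ such that $\|d(u_i-\tilde h_i)\|_{L^2(T_\rho)}\leq C\rho^J$. Lemma \ref{lem_expansion}, applied to $u_i-\tilde h_i$ to the order $K'+\frac12$, then gives
$$\|A_\nu(u_i)-b_{i\nu}\|_k\leq C\rho^{J-p},\qquad\nu\leq K'.$$
Also $\|d\tilde h_i\|_{L^2(T_\rho)}\leq C\rho^{1/2}$. So for small $\rho=\rho_0$, the conductivity $a_0$ is $(\rho_0,q_0)$-accurate, and (a), (b) hold with the better bounds $\frac12$ and $\frac\gamma2$.

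Define $\rho_{j+1}=\rho_j^{3/2}$. We take $\rho_0$ so small that
$$T_{4\rho_0}\subset U,\qquad\rho_0\leq\rho(q_0),\qquad\sum_j\rho_j\leq\tfrac12\min\{1,\gamma\}.$$
From now on $c$ is fixed. Let $q_{j+1}=q_j+1$ if $\rho_{j+1}\leq\rho(q_j+1)$, and let $q_{j+1}=q_j$ otherwise. Then $\rho_j\leq\rho(q_j)$ for all $j$, and $q_j\to\infty$.

Applying Proposition \ref{prop_step} repeatedly, we obtain conductivities $a_{j+1}=a_j+\phi_j$ such that $a_j$ is $(\rho_j,q_j)$-accurate. Indeed, (c) follows from part (iii) of the proposition, while (a) and (b) follow by summing the estimates in part (ii). By part (i), $\sum_j\phi_j$ converges in $C^\infty$. The limit $a$ of the $a_j$ is therefore a smooth conductivity, equal to $1$ outside $U$. Since each $a_j$ equals $1$ near $L$, the function $a-1$ vanishes to infinite order along $L$. The metric $g=a^{2/(n-2)}g_0$ satisfies assertion (i) of the theorem.

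The solutions $u_i^{(j)}=c^{-1}u^{a_j}_{\chi_i}$ converge in $\MH$ to $c^{-1}u^a_{\chi_i}$. Apply the last part of Lemma \ref{lem_expansion} on the fixed tube $T_{\rho_0}$, to the order $K+\frac12$. It shows that the coefficients $A_\nu(u_i^{(j)})$, $\nu\leq K$, are bounded in $C^\infty(L)$, and that the remainders are $\MO(r^{K+1/2})$ uniformly in $j$. By (c) and the triangular form of \eqref{eq_hat}, $A_\nu(u_i^{(j)})\to b_{i\nu}$ as distributions, and hence in $C^\infty$. Passing to the limit in the expansion gives
$$A_\nu(u^a_{\chi_i})=c\,b_{i\nu},\qquad\nu\leq K.$$
The Fermi coordinates of $g$ and $g_0$ agree to infinite order along $L$, so these are also the coefficients of $v^g_{\chi_i}$ with respect to $g$. Assertion (ii) follows by linearity.
\end{proof}

\section{Nondegenerate forms and examples}
In this section we deduce the remaining results by choosing the maps $b_\nu$.

\begin{proof}[Proof of Theorem \ref{thm_criterion}]
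Part (i) is Theorem \ref{thm_main} with $b_{1/2}=0$. If $v_\chi^g$ is nondegenerate, then $B$ trivializes $N^{-\frac32}$. The isomorphism class of this line bundle does not depend on the metric, and its triviality is equivalent to \eqref{eq_chern}.

Conversely, let $B_0$ be a nowhere vanishing section of $N^{-\frac32}$. Given $V$ as in (iii), choose a real linear map $\ell:H^1_-\to\CC$ with kernel $V$. Apply Theorem \ref{thm_main} with $K=\frac32$, $b_{1/2}=0$ and $b_{3/2}(\chi)=\ell(\chi)B_0$. Every $v^g_\chi$ is then bounded, with $B=c\,\ell(\chi)B_0$. This proves (iii). Choosing $V$ not to contain a given nonzero class completes the proof of (ii).
\end{proof}

The same argument applies to the $k$-nondegenerate forms of \cite{HeSalm}, for which $A_\nu\equiv0$ when $\nu<k+\frac12$ and $A_{k+1/2}$ has no zeros. A nonzero class has such a representative for some metric, or equivalently for some metric in each conformal class, if and only if $(2k+1)c_1(N^{\frac12})=0$.

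\begin{proof}[Proof of Corollary \ref{cor_links}]
When $n=3$ we have $H^2(L;\mathbb Z)=0$, so the first statement follows from Theorem \ref{thm_criterion}. For a link in $S^3$ the bundle $\MI$ exists and is unique, and $\tM$ is the usual double branched cover. The invariant part of $H^1(\tM;\RR)$ is $H^1(S^3;\RR)=0$, so $H^1_-=H^1(\tM;\RR)$. This space is nonzero if and only if $\det(L)=0$; see \cite[Chapter 9]{Lickorish}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_all}]
Take two disjoint flat $(n-1)$-disks $D_1,D_2$ in a coordinate ball, and let $L=\pa D_1\cup\pa D_2$. Let $\MI$ be trivial on $M\setminus(D_1\cup D_2)$, with a change of sign across the disks. Pushing $L$ outwards from the disks gives a section of the unit circle bundle of $N$ along which $\MI$ is trivial. This section lifts to $N^{\frac12}$, so \eqref{eq_chern} holds.

Let $f$ be a smooth function equal to $1$ near $D_1$ and $0$ near $D_2$. Then $df$ vanishes near the disks and defines a closed $\MI$ valued 1-form. Suppose that it equals $du$ for a section $u$ of $\MI$. The complement of the disks is connected, so $u=f+C$ there for a constant $C$. Near $L$ the section $u$ is parallel, hence zero. This gives $C=-1$ at $\pa D_1$ and $C=0$ at $\pa D_2$, a contradiction. Thus $H^1_-\neq0$. Now apply Theorem \ref{thm_main} as in the proof of Theorem \ref{thm_criterion}, with $U$ the given ball.
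\end{proof}

\end{document}
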